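\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.13in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Dini}{\left(\frac{d}{d\ell}\right)_{\!+}}

\title{\bf A spectral criterion for sharpness and critical exponent inequalities in Gaussian percolation}
\author{Claude}
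\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We adapt the ghost field method of Hutchcroft [\emph{Probab.\ Math.\ Phys.\ 2020}] to obtain a differential inequality for the cluster volume in level-set percolation of an invariant Gaussian field on a unimodular transitive graph. The inequality depends on the field only through the tail of its spectral density. It requires no positive association, no finite-range decomposition, and no pointwise rate of decay of correlations. It has the following consequences.
\begin{enumerate}
\item A subcritical phase exists, and the phase transition is sharp, under an integral condition of Dudley type. On $\Z^d$ it suffices that the spectral density belong to $L\log^{1+\eps}L$. The condition is optimal up to an iterated logarithm.
\item If the spectral density belongs to $L^p$ for some $p>1$, then the density of infinite clusters obeys a power-law lower bound. For example, $\beta\leq 10$ and $\gamma\leq 10(\delta-1)$ for every stationary Gaussian field on $\Z^d$ with square-summable covariance.
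\end{enumerate}
\end{abstract}

\section{Introduction}

Sharpness of a percolation phase transition is usually proven by showing that, once large clusters are rare, their probability has a large logarithmic derivative. For Bernoulli percolation such \emph{differential inequalities} go back to Menshikov \cite{Men} and to Aizenman and Barsky \cite{AB}. Duminil-Copin, Raoufi, and Tassion \cite{DRT} derived them from the OSSS inequality for decision trees \cite{OSSS}, and so extended them to models satisfying the FKG lattice condition. Hutchcroft \cite{Hut} then had the idea of letting the decision tree explore the clusters of a sparse independent set of vertices, a \emph{ghost field}, and of comparing the outcome with the event that the cluster $K$ of the origin has large volume. For $p$ bounded away from $0$ and $1$ this gives
\begin{equation}\label{eq:Hut}
\frac{d}{dp}\log \mathbf P_p(|K|\geq n)\geq \frac{c}{\mathbf E_p[1\wedge |K|/n]}-C .
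\end{equation}
The argument makes no use of the geometry of the graph. It needs only that the explored set has small density.

Much less is known for the level sets of Gaussian fields. Sharpness was proven for the free field on $\Z^d$ by Duminil-Copin, Goswami, Rodriguez, and Severo \cite{DGRS}, and for a class of smooth fields with integrable correlations by Severo \cite{Sev}. There are also results special to the plane \cite{MRV}. The most general theorem is due to Muirhead \cite{Mui}. It applies to Euclidean fields that have polynomially decaying correlations and admit a \emph{finite-range decomposition}, meaning that they are sums of independent finite-range fields. For these fields it also gives a power-law lower bound on the percolation probability. Muirhead singles out fields with no such decomposition as an open challenge, and suggests that logarithmic decay might be allowed if its exponent is large enough; see also \cite{CMN} for a recent account of what is open.

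Even the existence of a subcritical phase is not fully understood. It is known for fields on $\Z^d$ with bounded spectral density \cite{MoSt}, for the class of moving averages studied in \cite{MuSe}, and for fields whose correlations decay faster than $(\log|x|)^{-3}$ by a power of the logarithm \cite{MuiDec}. Beyond $\Z^d$ there is the further difficulty that coarse-graining is unavailable \cite{PS}.

In this paper we determine, up to an iterated logarithm, how heavy the tail of the spectral density may be for these properties to hold. We do so on all unimodular transitive graphs at once, and we show that a power-law bound needs no finite-range decomposition.

\medskip

\textbf{A differential inequality for Gaussian fields.}
Let $G=(V,E)$ be an infinite connected graph of finite degree $D$, and let $o\in V$. Let $\Gamma$ be a closed group of automorphisms of $G$ that is transitive and unimodular. The main example is a Cayley graph of a finitely generated group $\Gamma$, such as $\Z^d$. The word \textbf{invariant} always refers to $\Gamma$. Throughout, $\phi=(\phi_x)_{x\in V}$ is a centered Gaussian field with invariant law and unit variance.

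A vertex $x$ is \textbf{open} at level $\ell$ if $\phi_x\leq\ell$. Let $K_\ell$ be the open cluster of $o$, which is empty if $o$ is closed, and put
\[
P_n(\ell)=\P(|K_\ell|\geq n),\qquad \theta(\ell)=\P(|K_\ell|=\infty),\qquad \ell_c=\inf\{\ell:\theta(\ell)>0\}.
\]
The role of the denominator in \eqref{eq:Hut} is played by
\[
M_n(\ell)=\frac1n+(D+1)\,\E\Bigl[1\wedge \frac{|K_\ell|}{n}\Bigr],
\]
which increases with $\ell$ and converges to $(D+1)\theta(\ell)$ as $n\to\infty$.

We define the \textbf{spectral tail} $\sigma(A)$, for $A\geq1$, to be the infimum of those $s\geq 0$ for which $\phi$ has the law of a sum $\psi+\chi$ of independent invariant centered Gaussian fields such that
\[
\text{the covariance matrix of $\psi$ has norm at most $A$ on $\ell^2(V)$,}\qquad\text{and}\qquad \Var\chi_o\leq s^2 .
\]
Thus $\sigma$ is decreasing and at most $1$. If $\phi$ is a stationary field on $\Z^d$ with spectral density $\rho$, taken with respect to the uniform probability measure on the torus, then letting $\psi$ have density $\rho\wedge A$ shows that
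\begin{equation}\label{eq:tail}
\sigma(A)^2\leq\int(\rho-A)_+ .
\end{equation}
Our inequality is as follows, where $\Dini$ is the lower-right Dini derivative.

\begin{thm}\label{thm:diff}
There is a universal constant $m_0\in(0,1)$ such that if $M_n(\ell)\leq m\leq m_0$ then
\begin{equation}\label{eq:diff}
\Dini P_n(\ell)\geq \Psi(m)\,P_n(\ell),\qquad\text{where}\qquad
\Psi(m)=\frac{\sqrt{\log(1/m)}}{7\bigl(\sigma(m^{-1/5})+2m^{1/10}\bigr)} .
\end{equation}
\end{thm}

As in \cite{Hut}, we explore the clusters of a ghost field of intensity $1/n$. The obstacle is that the value of $\phi$ at one vertex carries information about the whole field, so that the probability that a vertex is queried no longer measures what the exploration learns. We replace this probability by an operator: the expectation of the orthogonal projection onto the span of the queried random variables. Each query adds at most one dimension to this span. The operator therefore has small von Neumann trace, \emph{whatever the correlations are}, and so it is small away from a small part of the spectrum.

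We resample that part of the spectrum entirely, and add a little noise to the rest. This changes each value of the field only slightly. On the other hand, an operator form of the Schramm--Steif inequality \cite{SS}, which we use in place of the OSSS inequality, shows that it destroys large clusters. Gaussian isoperimetry then forces the derivative in $\ell$ to be large. The use of isoperimetry as a substitute for Russo's formula comes from Dewan and Muirhead \cite{DM}, and the idea of resampling a component of small variance all at once comes from \cite{Mui}.

\subsection{Sharpness under an integral condition}

Our first application concerns fields that satisfy
\begin{equation}\label{eq:D}
\int_e^\infty\frac{\sigma(A)}{A\sqrt{\log A}}\,dA<\infty .
\end{equation}
This has the same form as the classical entropy condition for the continuity of a stationary Gaussian process \cite{Dud}, with the size of the spectral density in place of the frequency.

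\begin{thm}\label{thm:sharp}
If \eqref{eq:D} holds then $\ell_c>-\infty$, and the following hold.
\begin{enumerate}
\item For every $\ell<\ell_c$ there exists $c>0$ such that
\[
\P(|K_\ell|\geq n)\leq\exp\left[-\frac{c\sqrt{\log n}}{\sigma(n^{1/15})+n^{-1/30}}\right]
\]
for all sufficiently large $n$. In particular, $|K_\ell|$ has finite moments of all orders.
\item There is an increasing function $\vartheta:(0,\infty)\to(0,1)$, depending only on $D$ and $\sigma$, such that $\theta(\ell)\geq\vartheta(\ell-\ell_c)$ for every $\ell>\ell_c$.
\end{enumerate}
\end{thm}

On $\Z^d$, item 1 and a union bound show that annulus crossing probabilities tend to zero at every $\ell<\ell_c$. This is the equality of critical parameters studied in \cite{DGRS,Mui}. By \eqref{eq:tail}, the theorem applies in each of the following cases.
\begin{itemize}
\item $\int\rho\log^{1+\eps}(2+\rho)<\infty$ for some $\eps>0$.
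\item $\rho(\xi)\leq C|\xi|^{-d}\log^{-1-\alpha}(e+1/|\xi|)$ for some $\alpha>1$. This is the singularity that produces correlations of order $(\log|x|)^{-\alpha}$.
\item $\rho$ is bounded. If moreover $\rho$ vanishes on an open set, as for a band-limited field, then there is no finite-range decomposition, since a finite-range summand would have a trigonometric polynomial as its density. Also, the densities $\rho(\xi)=1+\sum_j2^{-j}\cos(n_j\xi_1)$, with $n_j$ growing quickly, have covariances that decay more slowly than any prescribed rate along a subsequence.
\end{itemize}

Condition \eqref{eq:D} holds when $\sigma(A)=O((\log A)^{-1/2}(\log\log A)^{-1-\eps})$. The next result shows that the iterated logarithm cannot simply be dropped.

\begin{prop}\label{prop:example}
There is a stationary Gaussian field on the triangular lattice such that $\sigma(A)=O((\log A)^{-1/2})$ and
$\P(|K_\ell|\geq n)\geq\frac14n^{-1-12\ell^2}$ for every $\ell\in\R$ and $n\geq2$.
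\end{prop}

Since our estimates depend only on $D$ and $\sigma$, they also give one half of a locality theorem. Say that $(G_j,\phi^j)$ \textbf{converges locally} to $(G,\phi)$ if, for each $r$, the balls of radius $r$ in $G_j$ can eventually be identified with that in $G$ in such a way that the covariances converge.

\begin{corollary}\label{cor:local}
Suppose that $(G_j,\phi^j)$ converges locally to $(G,\phi)$, and that the spectral tails of the fields $\phi^j$ are bounded by a single decreasing function satisfying \eqref{eq:D}. Then $\liminf_j\ell_c(G_j,\phi^j)\geq\ell_c(G,\phi)$.
\end{corollary}

\subsection{Critical exponent inequalities}

Recall that the exponents $\beta,\gamma,\delta$ are defined, when they exist, by
\[
\theta(\ell_c+\eps)=\eps^{\beta+o(1)},\qquad \E|K_{\ell_c-\eps}|=\eps^{-\gamma+o(1)},\qquad P_n(\ell_c)=n^{-1/\delta+o(1)} .
\]
When the spectral tail decays polynomially, \eqref{eq:diff} gives power-law bounds.

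\begin{thm}\label{thm:power}
Suppose that $\sigma(A)\leq C_0A^{-a}$ for every $A\geq1$, where $0<a\leq1/2$.
\begin{enumerate}
\item For every $\ell<\ell_c$ there exists $c>0$ such that $P_n(\ell)\leq\exp(-cn^{a/15})$ for all sufficiently large $n$.
\item For every $\kappa>5/a$ there exists $c=c(D,C_0,a,\kappa)>0$ such that
\[
\theta(\ell)\geq c\,(\ell-\ell_c)^{\kappa}\qquad\text{whenever }\ell_c<\ell\leq\ell_c+1 .
\]
\item If $\ell_0\in\R$ and $\delta>1$ are such that $P_n(\ell_0)=O(n^{-1/\delta})$, then for every $k\geq1$ there exists $C_k$ such that
\[
\E\bigl[|K_\ell|^k\bigr]\leq C_k(\ell_0-\ell)^{-\frac5a(k\delta-1)}\qquad\text{whenever }\ell_0-1\leq\ell<\ell_0 .
\]
\end{enumerate}
\end{thm}

Thus $\beta\leq5/a$ and $\gamma\leq\frac5a(\delta-1)$. The hypothesis holds with $a=1/2$ for every invariant field whose covariance matrix is bounded on $\ell^2(V)$. On $\Z^d$ it holds with $a=(p-1)/2$ if $\rho\in L^p$ with $1<p\leq2$, since then $\int(\rho-A)_+\leq A^{1-p}\int\rho^p$. Taking $p=2$ gives the following.

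\begin{corollary}
For every stationary Gaussian field on $\Z^d$ with square-summable covariance, $\beta\leq10$ and $\gamma\leq10(\delta-1)$ whenever these exponents exist and $\delta>1$.
\end{corollary}

We have not tried to optimize these constants. For particular fields with a finite-range decomposition, such as the free field on $\Z^d$, the bound on $\beta$ in \cite{Mui} is better. We also stress two limitations. We treat percolation on graphs and not in the continuum, where no finite number of linear queries decides a connection. And \eqref{eq:D} fails when the spectral measure has a singular part, as it does for monochromatic random waves.

\section{Background}

\subsection{Invariant operators}

Unimodularity of $\Gamma$ means that the \textbf{mass-transport principle} holds \cite[Chapter 8]{LP}: if $F:V^2\to[0,\infty]$ is invariant under the diagonal action of $\Gamma$, then $\sum_yF(o,y)=\sum_xF(x,o)$. Let $H=\ell^2(V)$, with standard basis $(e_x)_{x\in V}$. A bounded operator $B$ on $H$ is \textbf{invariant} if it commutes with the action of $\Gamma$. Taking $F(x,y)=B(x,y)^2$ shows that such an operator satisfies
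\begin{equation}\label{eq:adjoint}
\|Be_o\|=\|B^*e_o\| .
\end{equation}
The next lemma is an instance of the standard fact that an operator cannot increase von Neumann dimension; see \cite[Section 5]{AL} for the trace on unimodular random networks.

\begin{lem}\label{lem:trace}
Let $Q$ be a bounded invariant operator and let $T$ be a random subset of $V$ with invariant law. Let $P_T$ be the orthogonal projection onto the closed span of $\{Qe_x:x\in T\}$. Then $R=\E P_T$ is invariant, $0\leq R\leq I$, and
\[
R(o,o)\leq\P(o\in T).
\]
\end{lem}

\begin{proof}
Only the last claim needs proof. Let $\one_T$ be the projection onto $\ell^2(T)$, let $B=Q\one_T$, and let $U$ be the partial isometry in the polar decomposition of $B$. Since $U$ is the strong limit of $B(B^*B+\eta)^{-1/2}$ as $\eta\downarrow0$, it is a measurable and equivariant function of $T$. The operator $UU^*$ is the projection onto the closure of the range of $B$, so it equals $P_T$. The operator $U^*U$ is the projection onto $(\ker B)^\perp\subseteq\ell^2(T)$, so it is at most $\one_T$. By the mass-transport principle,
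\[
R(o,o)=\sum_y\E\bigl[U(o,y)^2\bigr]=\sum_x\E\bigl[U(x,o)^2\bigr]=\E\bigl[U^*U(o,o)\bigr]\leq\P(o\in T).\qedhere
\]
\end{proof}

\subsection{A derivative inequality}

For a real function $F$ we write $\Dini F(\ell)=\liminf_{\eta\downarrow0}(F(\ell+\eta)-F(\ell))/\eta$. If $F$ is increasing and this quantity is at least $c$ throughout an interval, then $F$ increases by at least $c$ times the length of the interval.

Let $\Phi$ be the standard normal distribution function and let $\mathcal I=\Phi'\circ\Phi^{-1}$, with $\mathcal I(0)=\mathcal I(1)=0$. Recall that
\begin{equation}\label{eq:profile}
\mathcal I(q)\sim q\sqrt{2\log(1/q)}\qquad\text{as }q\downarrow0 .
\end{equation}
The Gaussian isoperimetric inequality \cite{Bor} states that if a Borel set in $\R^N$ has standard Gaussian measure $q$, then its closed Euclidean $r$-neighbourhood has measure at least $\Phi(\Phi^{-1}(q)+r)$. The following consequence is a form of the Russo-type inequalities of \cite{DM,Mui}.

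\begin{lem}\label{lem:russo}
Let $v>0$ and let $\cH$ be a $\sigma$-algebra conditionally on which $\phi$ is Gaussian with all variances at most $v^2$. If $q=\P(|K_\ell|\geq n\mid\cH)$, then
\[
\Dini P_n(\ell)\geq\frac1v\,\E[\mathcal I(q)] .
\]
\end{lem}

\begin{proof}
The event $\{|K_\ell|\geq n\}$ depends only on the values of $\phi$ in the ball of radius $n$ around $o$. Given $\cH$, these values are an affine function of a standard Gaussian vector, and each of them is $v$-Lipschitz in that vector. Moving the vector by at most $\eta/v$ thus changes each value by at most $\eta$, and so takes the event $\{|K_\ell|\geq n\}$ into the event $\{|K_{\ell+\eta}|\geq n\}$. Hence
\[
\P(|K_{\ell+\eta}|\geq n\mid\cH)\geq\Phi\bigl(\Phi^{-1}(q)+\eta/v\bigr).
\]
Subtract $q$, divide by $\eta$, take expectations, and apply Fatou's lemma.
\end{proof}

\subsection{Linear decision trees and the Schramm--Steif inequality}

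Let $W$ be an isonormal Gaussian process on $H$, so that $W(u)=\sum_xu(x)W_x$ for independent standard normal variables $W_x$. Let $\cF_0$ be a $\sigma$-algebra independent of $W$. A \textbf{linear decision tree} is a sequence of random vectors $u_1,u_2,\ldots$, with values in a fixed countable subset of $H$, such that $u_{j+1}$ is measurable with respect to
\[
\cF_j=\sigma\bigl(\cF_0,W(u_1),\ldots,W(u_j)\bigr)
\]
for each $j\geq0$. Let $\cF_\infty$ be the $\sigma$-algebra generated by all the $\cF_j$. Let $P_j$ be the orthogonal projection onto the span of $u_1,\ldots,u_j$, and let $P_\infty$ be the increasing limit of the $P_j$. We call $R=\E P_\infty$ the \textbf{revealment operator} of the tree. If the $u_j$ are basis vectors, then $R$ is the diagonal matrix of the usual revealment probabilities.

Given an orthogonal projection $\Pi$ on $H$ and $t\in(0,1)$, we define a noisy observation of $W$ by
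\begin{equation}\label{eq:Y}
Y(u)=\sqrt{1-t}\,W(u)+\sqrt t\,\widetilde W(u),\qquad u\in\Pi H,
\end{equation}
where $\widetilde W$ is a copy of $W$ independent of everything else. Note that $Y$ is an isonormal process on $\Pi H$.

The proof of the next proposition follows that of Schramm and Steif \cite[Theorem 1.8]{SS}. Versions of their inequality have been used for white noise revealed cell by cell \cite{GV} and for Poisson processes \cite{LPY}. The point here is that the queried vectors need not be orthogonal.

\begin{prop}\label{prop:SS}
Consider a linear decision tree with revealment operator $R$, and suppose that $\Pi R\,\Pi\leq\eps I$. Then every $\cF_\infty$-measurable $g\in L^2$ satisfies
\[
\Var\bigl(\E[g\mid Y]\bigr)\leq\frac{\eps}{t^2}\,\E[g^2].
\]
\end{prop}

\begin{proof}
We use the Wiener chaos decomposition \cite{Jan}. For $k\geq1$ and a symmetric tensor $w\in H^{\otimes k}$, let $I_k(w)$ be the corresponding multiple integral with respect to $W$. It has mean zero and second moment $k!\|w\|^2$.

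Fix $j$. For any $a_1,\ldots,a_j$, the event $\{u_1=a_1,\ldots,u_j=a_j\}$ is determined by $\cF_0$ and $W(a_1),\ldots,W(a_j)$. It follows that, given $\cF_j$, the restriction of $W$ to $P_jH$ is known, while its restriction to $(I-P_j)H$ is an isonormal process. As a function of the latter process, $I_k(w)$ lies in the sum of the chaoses of order at most $k$. Its component of order $k$ has kernel $(I-P_j)^{\otimes k}w$, whatever the values already revealed. Consequently
\[
\Var\bigl(I_k(w)\mid\cF_j\bigr)\geq k!\,\bigl\langle w,(I-P_j)^{\otimes k}w\bigr\rangle
\geq k!\,\|w\|^2-k\cdot k!\,\bigl\langle w,(P_j\otimes I^{\otimes(k-1)})w\bigr\rangle .
\]
The second step uses the symmetry of $w$ and the inequality $\prod_i(I-E_i)\geq I-\sum_iE_i$ for commuting orthogonal projections $E_i$. We take expectations, use that $\E P_j\leq R$, and let $j\to\infty$ to obtain
\[
\E\Bigl[\E[I_k(w)\mid\cF_\infty]^2\Bigr]\leq k\cdot k!\,\bigl\langle w,(R\otimes I^{\otimes(k-1)})w\bigr\rangle .
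\]
If $w\in(\Pi H)^{\otimes k}$, the right side is at most $k\eps\cdot k!\|w\|^2$.

For such $w$, let $I_k^Y(w)$ be the multiple integral with respect to $Y$. Mehler's formula gives $\E[I_k^Y(w)\mid W,\cF_0]=(1-t)^{k/2}I_k(w)$. Since $g$ is $\cF_\infty$-measurable, Cauchy--Schwarz yields
\[
\E\bigl[g\,I_k^Y(w)\bigr]^2=(1-t)^k\,\E\bigl[g\,\E[I_k(w)\mid\cF_\infty]\bigr]^2\leq k(1-t)^k\eps\,\E[g^2]\,\E\bigl[I_k^Y(w)^2\bigr].
\]
Thus the projection of $g$ onto the $k$th chaos of $Y$ has second moment at most $k(1-t)^k\eps\,\E[g^2]$. The claim follows since $\sum_{k\geq1}k(1-t)^k\leq t^{-2}$.
\end{proof}

\section{Derivation of the differential inequality}

The main step is to show that a large cluster is unpredictable even from an observation that determines every value of the field to high accuracy.

\begin{prop}\label{prop:main}
Suppose that $M_n(\ell)\leq m<1$. Then there is a $\sigma$-algebra $\cH$, possibly on an enlarged probability space, with the following properties.
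\begin{enumerate}
\item Given $\cH$, the field $\phi$ is Gaussian with all variances at most $\bigl(\sigma(m^{-1/5})+2m^{1/10}\bigr)^2$.
\item The conditional probability $q=\P(|K_\ell|\geq n\mid\cH)$ satisfies $\E[q^2]\leq8m^{1/5}P_n(\ell)$.
\end{enumerate}
\end{prop}

\begin{proof}
Set
\[
A=m^{-1/5},\qquad t=m^{1/5},\qquad\eps=m^{3/5},\qquad s=\sigma(A)+\tfrac12m^{1/10}.
\]
Write $\phi=\psi+\chi$ as in the definition of $\sigma(A)$, with $\Var\chi_o\leq s^2$. Let $Q$ be the positive square root of the covariance operator of $\psi$. It is invariant, with $\|Q\|^2\leq A$ and $\|Qe_x\|\leq1$. We may assume that
\[
\phi_x=W(Qe_x)+\chi_x\qquad\text{for every }x\in V,
\]
where $W$ is isonormal and independent of $\chi$. Independently of $W$ and $\chi$, let the \textbf{ghost field} $\cG\subseteq V$ contain each vertex independently with probability $1-e^{-1/n}$. Put $\cF_0=\sigma(\chi,\cG)$.

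Fix an enumeration of $V$. At each step, query the first vertex $x$ that has not yet been queried and that either belongs to $\cG$ or is adjacent to a queried open vertex. To query $x$ is to reveal $W(Qe_x)$, and hence $\phi_x$. Since $\cG$ is almost surely infinite, this defines a linear decision tree. A vertex that becomes eligible is queried after finitely many further steps. The set $T$ of all queried vertices therefore consists of $\cG$, the open clusters that meet $\cG$, and the neighbours of these clusters. In particular the law of $T$ is invariant.

If $o\in T$, then either $o\in\cG$, or the cluster of $o$ or of one of its $D$ neighbours meets $\cG$. A cluster of size $k$ meets $\cG$ with probability $1-e^{-k/n}\leq1\wedge k/n$, so
\[
\P(o\in T)\leq M_n(\ell)\leq m .
\]
By Lemma \ref{lem:trace}, the revealment operator $R$ of the tree is invariant and satisfies $R(o,o)\leq m$.

Let $\Pi$ be the spectral projection of $R$ for the interval $[0,\eps]$, and let $\Pi^\perp=I-\Pi$. These projections are invariant, and
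\[
\Pi R\,\Pi\leq\eps I\qquad\text{and}\qquad\Pi^\perp\leq R/\eps .
\]
Define $Y$ by \eqref{eq:Y}, and let $\cH$ be the $\sigma$-algebra it generates.

We first prove item 1. The pair $(\phi,Y)$ is jointly Gaussian, and $\E[W(u)\mid Y]=\sqrt{1-t}\,Y(\Pi u)$ for $u\in H$. Therefore
\[
\Var(\phi_x\mid\cH)=t\|\Pi Qe_x\|^2+\|\Pi^\perp Qe_x\|^2+\Var\chi_x .
\]
By invariance and \eqref{eq:adjoint},
\[
\|\Pi^\perp Qe_x\|^2=\|Q\,\Pi^\perp e_o\|^2\leq A\,\Pi^\perp(o,o)\leq\frac{Am}{\eps}=m^{1/5}.
\]
Hence $\Var(\phi_x\mid\cH)\leq s^2+2m^{1/5}\leq(s+\sqrt2\,m^{1/10})^2$. This proves item 1, since $\frac12+\sqrt2<2$.

We now prove item 2. As in \cite{Hut}, we compare the event of interest with one that the tree computes. Let
\[
f=\one(|K_\ell|\geq n)\qquad\text{and}\qquad g=f\cdot\one(K_\ell\cap\cG\neq\emptyset).
\]
The tree reveals every cluster that meets $\cG$ together with its boundary, so $g$ is $\cF_\infty$-measurable. Since $\cG$ is independent of $(\phi,Y)$, we have $\E[g\mid\phi,Y]\geq(1-e^{-1})f\geq f/2$, and hence $q\leq2\,\E[g\mid Y]$. We also have
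\[
\E[g^2]=\E g\leq P_n(\ell)\leq M_n(\ell)\leq m .
\]
Proposition \ref{prop:SS} now gives
\[
\E[q^2]\leq4\Bigl((\E g)^2+\frac{\eps}{t^2}\,\E g\Bigr)\leq4\bigl(m+m^{1/5}\bigr)P_n(\ell)\leq8m^{1/5}P_n(\ell).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diff}]
By \eqref{eq:profile} we may choose $m_0\leq2^{-40}$ so that $\mathcal I(r)\geq r\sqrt{\log(1/r)}$ for $0<r\leq m_0^{1/10}$. Let $\cH$ and $q$ be as in Proposition \ref{prop:main}. Then
\[
\E\bigl[q\,\one(q>m^{1/10})\bigr]\leq m^{-1/10}\,\E[q^2]\leq8m^{1/10}P_n(\ell)\leq\tfrac12P_n(\ell).
\]
Since $\E q=P_n(\ell)$, it follows that
\[
\E[\mathcal I(q)]\geq\sqrt{\tfrac1{10}\log(1/m)}\;\E\bigl[q\,\one(q\leq m^{1/10})\bigr]\geq\frac{\sqrt{\log(1/m)}}{2\sqrt{10}}\,P_n(\ell).
\]
We conclude by Lemma \ref{lem:russo}, noting that $2\sqrt{10}<7$.
\end{proof}

Both $P_n$ and $M_n$ increase with $\ell$. Integrating the resulting bound on the Dini derivative of $\log P_n$ shows that, for every $\eta\geq0$,
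\begin{equation}\label{eq:integrated}
M_n(\ell)\leq m\leq m_0\qquad\Longrightarrow\qquad P_n(\ell-\eta)\leq P_n(\ell)\,e^{-\eta\Psi(m)} .
\end{equation}
(If $P_n(\ell-\eta)=0$ there is nothing to prove, and otherwise $\log P_n$ is finite on $[\ell-\eta,\ell]$.)

\section{Analysis of the differential inequality}

\subsection{Sharpness of the phase transition}

Assume \eqref{eq:D}. Let $w(x)=\sigma(e^{x/5})+2e^{-x/10}$ for $x>0$, so that $w$ is decreasing and $\Psi(e^{-x})=\sqrt x/(7w(x))$. For $J\geq1$ define
\[
\Xi(J)=28\sum_{k\geq0}\sqrt{2^kJ}\;w(2^kJ).
\]
Since $\sqrt x\,w(x)\leq2\int_{x/2}^xw(y)y^{-1/2}\,dy$, we have $\Xi(J)\leq56\int_{J/2}^\infty w(y)y^{-1/2}\,dy$. The substitution $A=e^{y/5}$ shows that this integral is finite by \eqref{eq:D}. Thus
\begin{equation}\label{eq:limits}
\Xi(J)\to0\quad\text{as }J\to\infty,\qquad\text{and}\qquad\sqrt x\,w(x)\to0\quad\text{as }x\to\infty .
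\end{equation}
Fix $J_0=J_0(D)\geq1$ such that $e^{-J_0}\leq m_0$ and $(2D+3)e^{-2J_0}\leq1$. The next lemma is a finite-size criterion from which all our conclusions follow.

\begin{lem}\label{lem:criterion}
If $J\geq J_0$ and $M_{n_0}(\ell_0)\leq e^{-J}$, then
\[
P_n\bigl(\ell_0-\Xi(J)\bigr)\leq(n_0/n)^{2/5}\qquad\text{for every }n\geq1 .
\]
In particular, $\ell_c\geq\ell_0-\Xi(J)$.
\end{lem}

\begin{proof}
For $k\geq0$ let
\[
J_k=2^kJ,\qquad\ell_{k+1}=\ell_k-28\sqrt{J_k}\,w(J_k),\qquad n_{k+1}=\lceil e^{4J_k}\rceil\,n_k .
\]
We claim that $M_{n_k}(\ell_k)\leq e^{-J_k}$ for every $k$. This holds for $k=0$. If it holds for some $k$, then \eqref{eq:integrated} gives
\begin{equation}\label{eq:step}
P_{n_k}(\ell_{k+1})\leq e^{-4J_k}.
\end{equation}
Splitting the expectation in the definition of $M$ according to whether the cluster has at least $n_k$ vertices, we deduce that
\[
M_{n_{k+1}}(\ell_{k+1})\leq\frac1{n_{k+1}}+(D+1)\Bigl(P_{n_k}(\ell_{k+1})+\frac{n_k}{n_{k+1}}\Bigr)\leq(2D+3)e^{-4J_k}\leq e^{-J_{k+1}} .
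\]
This proves the claim, and so \eqref{eq:step} holds for every $k$.

Now $\ell_k$ decreases to $\ell_0-\Xi(J)$, and $\log(n_{k+1}/n_0)\leq\sum_{i\leq k}5J_i\leq10J_k$. If $n_k\leq n\leq n_{k+1}$, then
\[
P_n(\ell_0-\Xi(J))\leq P_{n_k}(\ell_{k+1})\leq e^{-4J_k}\leq(n_0/n)^{2/5}.
\]
The bound is trivial for $n<n_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
We have $M_n(\ell)\leq1/n+(D+1)\Phi(\ell)$, which is at most $e^{-J_0}$ when $n$ and $-\ell$ are large. Hence $\ell_c>-\infty$ by Lemma \ref{lem:criterion}.

For item 1, choose $\ell<\ell_1<\ell_2<\ell_c$, and then $J\geq J_0$ with $\Xi(J)\leq\ell_2-\ell_1$. Since $\theta(\ell_2)=0$, there exists $n_0$ with $M_{n_0}(\ell_2)\leq e^{-J}$. Lemma \ref{lem:criterion} gives $P_n(\ell_1)\leq(n_0/n)^{2/5}$ for every $n$, so that
\[
M_n(\ell_1)=\frac1n+\frac{D+1}{n}\sum_{j=1}^nP_j(\ell_1)=O(n^{-2/5}).
\]
For large $n$ we may therefore apply \eqref{eq:integrated} with $m=n^{-1/3}$, obtaining
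\[
P_n(\ell)\leq\exp\bigl[-(\ell_1-\ell)\Psi(n^{-1/3})\bigr].
\]
This is the stated bound. By \eqref{eq:limits} we have $\Psi(e^{-x})/x\to\infty$, so the bound decays faster than every power of $n$.

For item 2, let $\ell>\ell_c$. We claim that
\begin{equation}\label{eq:theta}
\theta(\ell)\geq\frac{e^{-J}}{D+1}\qquad\text{for every $J\geq J_0$ with }\Xi(J)<\ell-\ell_c .
\end{equation}
Indeed, otherwise $M_{n_0}(\ell)\leq e^{-J}$ for some $n_0$, and Lemma \ref{lem:criterion} gives the contradiction $\ell_c\geq\ell-\Xi(J)>\ell_c$. We may thus take
\[
\vartheta(\eta)=\sup\Bigl\{\frac{e^{-J}}{D+1}:J\geq J_0,\ \Xi(J)<\eta\Bigr\},
\]
which is positive by \eqref{eq:limits}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
Let $\bar\Xi$ be defined as $\Xi$ is, but using the common bound on the spectral tails. Choose $\ell<\ell_1<\ell_c(G,\phi)$, then $J\geq J_0$ with $\bar\Xi(J)\leq\ell_1-\ell$, and then $n_0$ such that $M_{n_0}(\ell_1)<e^{-J}$ for $(G,\phi)$. The quantity $M_{n_0}(\ell_1)$ depends only on the field in a finite ball. It is continuous under local convergence because the one-dimensional marginals have no atoms. So the same inequality holds for $(G_j,\phi^j)$ when $j$ is large, and Lemma \ref{lem:criterion} gives $\ell_c(G_j,\phi^j)\geq\ell$.
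\end{proof}

\subsection{Critical exponent inequalities}

\begin{proof}[Proof of Theorem \ref{thm:power}]
The hypothesis implies \eqref{eq:D}. Since $a\leq1/2$, it also gives
\[
w(x)\leq(C_0+2)e^{-ax/5}\qquad\text{and}\qquad\Psi(m)\geq c\,m^{-a/5}\quad\text{for }m\leq m_0 .
\]
Item 1 is immediate from item 1 of Theorem \ref{thm:sharp}.

For item 2, the bound on $w$ shows that for each $\kappa>5/a$ there exists $C=C(C_0,a,\kappa)$ such that $\Xi(J)\leq Ce^{-J/\kappa}$ for every $J\geq1$. It remains to apply \eqref{eq:theta} with
\[
J=\max\Bigl\{J_0,\ \kappa\log\frac{2C}{\ell-\ell_c}\Bigr\}.
\]

For item 3, the hypothesis gives $M_n(\ell_0)\leq Cn^{-1/\delta}$. Write $\eta=\ell_0-\ell\in(0,1]$ and $b=a/(5\delta)$. By \eqref{eq:integrated}, after increasing the constant to account for small $n$,
\[
P_n(\ell)\leq C'n^{-1/\delta}\exp\bigl(-c'\eta\,n^b\bigr)\qquad\text{for every }n\geq1 .
\]
Comparing the sum with an integral, we obtain
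\[
\E\bigl[|K_\ell|^k\bigr]\leq k\sum_{n\geq1}n^{k-1}P_n(\ell)\leq C_k\,\eta^{-(k-1/\delta)/b}=C_k\,\eta^{-\frac5a(k\delta-1)} .\qedhere
\]
\end{proof}

\subsection{A borderline example}

\begin{proof}[Proof of Proposition \ref{prop:example}]
View the triangular lattice as the Cayley graph of $\Z^2$ with generators $\pm(1,0)$, $\pm(0,1)$, and $\pm(1,-1)$. Let $\Lambda_L=\{1,\ldots,L\}^2$ and $L_k=2^{2^k}$. Let $(W^k_y)_{k\geq1,\,y\in\Z^2}$ be independent standard normal variables, and define
\[
\psi^k_x=\frac1{L_k}\sum_{y\in x+\Lambda_{L_k}}W^k_y,\qquad\phi=\sum_{k\geq1}2^{-k/2}\psi^k .
\]
Each $\psi^k$ has unit variance and a covariance operator of norm $L_k^2$, and $\phi$ has unit variance. If $L_j^2\leq A\leq L_{j+1}^2$, then splitting the sum after its $j$th term gives $\sigma(A)^2\leq2^{-j}\leq4/\log_2A$.

The rhombus $\Lambda_n$ contains either a left-right crossing in $\{\phi\leq0\}$ or a top-bottom crossing in $\{\phi>0\}$, but not both. The law of $\phi$ is invariant under changing its sign and under exchanging the two coordinates, so each of these events has probability $1/2$.

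Let $\mathcal E$ be the event that $\Lambda_n$ has a left-right crossing in $\{\phi\leq\ell\}$, and let $k\geq1$ be minimal with $n\leq L_k$. Then $2^k\leq2\log_2n$. Let $u$ be the shift that adds $\ell\,2^{k/2}/L_k$ to $W^k_y$ for each $y\in\Lambda_{2L_k}$. This shift adds $\ell$ to $\phi$ on $\Lambda_n$, and
\[
\|u\|^2=4\ell^22^k\leq12\ell^2\log n .
\]
By the Cameron--Martin formula and Cauchy--Schwarz,
\[
\tfrac14=\P(W+u\in\mathcal E)^2\leq e^{\|u\|^2}\P(W\in\mathcal E),
\]
so that $\P(\mathcal E)\geq\frac14n^{-12\ell^2}$. On $\mathcal E$, one of the $n$ vertices on the left side of $\Lambda_n$ lies in a cluster of size at least $n$. The claim follows by a union bound.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AB} M.~Aizenman and D.~J.~Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.} 108 (1987).

\bibitem{AL} D.~Aldous and R.~Lyons. Processes on unimodular random networks. \emph{Electron. J. Probab.} 12 (2007).

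\bibitem{Bor} C.~Borell. The Brunn--Minkowski inequality in Gauss space. \emph{Invent. Math.} 30 (1975).

\bibitem{CMN} A.~Chiarini, S.~Muirhead, and M.~Nitzschner. Minimal surfaces and disconnection in strongly correlated percolation models. arXiv:2612.04062.

\bibitem{DM} V.~Dewan and S.~Muirhead. Upper bounds on the one-arm exponent for dependent percolation models. \emph{Probab. Theory Related Fields} 185 (2023).

\bibitem{Dud} R.~M.~Dudley. The sizes of compact subsets of Hilbert space and continuity of Gaussian processes. \emph{J. Funct. Anal.} 1 (1967).

\bibitem{DGRS} H.~Duminil-Copin, S.~Goswami, P.-F.~Rodriguez, and F.~Severo. Equality of critical parameters for percolation of Gaussian free field level sets. \emph{Duke Math. J.} 172 (2023).

\bibitem{DRT} H.~Duminil-Copin, A.~Raoufi, and V.~Tassion. Sharp phase transition for the random-cluster and Potts models via decision trees. \emph{Ann. of Math.} 189 (2019).

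\bibitem{GV} C.~Garban and H.~Vanneuville. Bargmann--Fock percolation is noise sensitive. \emph{Electron. J. Probab.} 25 (2020).

\bibitem{Hut} T.~Hutchcroft. New critical exponent inequalities for percolation and the random cluster model. \emph{Probab. Math. Phys.} 1 (2020).

\bibitem{Jan} S.~Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.

\bibitem{LPY} G.~Last, G.~Peccati, and D.~Yogeshwaran. Phase transitions and noise sensitivity on the Poisson space via stopping sets and decision trees. \emph{Random Structures Algorithms} 63 (2023).

\bibitem{LP} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem{Men} M.~V.~Menshikov. Coincidence of critical points in percolation problems. \emph{Soviet Math. Dokl.} 33 (1986).

\bibitem{MoSt} S.~A.~Molchanov and A.~K.~Stepanov. Percolation in random fields I. \emph{Theoret. and Math. Phys.} 55 (1983).

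\bibitem{MuiDec} S.~Muirhead. A sprinkled decoupling inequality for Gaussian processes and applications. \emph{Electron. J. Probab.} 28 (2023). arXiv:2302.06309.

\bibitem{Mui} S.~Muirhead. Percolation of strongly correlated Gaussian fields II. \emph{Ann. Probab.} 52 (2024). arXiv:2206.10724.

\bibitem{MRV} S.~Muirhead, A.~Rivera, and H.~Vanneuville, with an appendix by L.~K\"ohler-Schindler. The phase transition for planar Gaussian percolation models without FKG. \emph{Ann. Probab.} 51 (2023).

\bibitem{MuSe} S.~Muirhead and F.~Severo. Percolation of strongly correlated Gaussian fields I. Decay of subcritical connection probabilities. \emph{Probab. Math. Phys.} 5 (2024).

\bibitem{OSSS} R.~O'Donnell, M.~Saks, O.~Schramm, and R.~A.~Servedio. Every decision tree has an influential variable. \emph{Proc. 46th FOCS} (2005).

\bibitem{PS} C.~Panagiotis and F.~Severo. Analyticity of Gaussian free field percolation observables. \emph{Comm. Math. Phys.} 396 (2022).

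\bibitem{SS} O.~Schramm and J.~E.~Steif. Quantitative noise sensitivity and exceptional times for percolation. \emph{Ann. of Math.} 171 (2010).

\bibitem{Sev} F.~Severo. Sharp phase transition for Gaussian percolation in any dimension. \emph{Ann. H. Lebesgue} 5 (2022). arXiv:2105.05219.

\end{thebibliography}

\end{document}
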